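\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\dbar}{\ov{\partial}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Pluriharmonic currents and the Calabi--Yau equation]{Pluriharmonic currents, Lefschetz fibrations and Donaldson's conjecture on the Calabi--Yau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

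\begin{abstract}
We study the a priori estimates conjectured by Donaldson for the Calabi--Yau equation on symplectic four-manifolds. For an arbitrary tamed almost complex structure, we prove that a sequence of solutions blows up exactly when its area on some positive pluriharmonic current tends to zero. It follows that solutions never blow up on a set of finite two-dimensional measure, such as a pseudoholomorphic curve. We then prove the conjecture for pseudoholomorphic Lefschetz fibrations with large base, for all volume forms. In particular, every compact symplectic four-manifold has a blow-up carrying an almost K\"ahler structure for which the conjecture holds.
\end{abstract}
\maketitle

\section{Introduction}
By Yau's theorem \cite{Y}, a K\"ahler class on a compact complex manifold contains exactly one K\"ahler form with a given normalized volume form. The same problem can be posed without integrability. A symplectic form $\Omega$ \emph{tames} an almost complex structure $J$ if $\Omega(X,JX)>0$ for $X\neq0$, and it is \emph{compatible} with $J$, or \emph{almost K\"ahler}, if it is also $J$-invariant. Given a taming form $\Omega$ and a volume form $\sigma$ on a compact four-manifold $M$, the \emph{Calabi--Yau equation} asks for a compatible form $\omega$ such that
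\begin{equation}\label{CY}
\omega^2=\sigma\,,\qquad [\omega]=[\Omega]\,.
\end{equation}
Donaldson conjectured in \cite{D2} that the solutions satisfy $C^\infty$ a priori bounds.

In this paper $J$ and $\Omega$ are fixed and $\sigma$ varies. A \emph{Calabi--Yau sequence} is a sequence of compatible forms $\omega_j\in[\Omega]$ such that the functions $\log(\omega_j^2/\Omega^2)$ are bounded in $C^\infty$. We say that \emph{Donaldson's conjecture holds for $(M,J,\Omega)$} if every Calabi--Yau sequence is bounded in $C^\infty$. The \emph{blow-up set} of a sequence is the compact set of points having no neighbourhood on which the forms $\omega_j$ are uniformly bounded.

Weinkove \cite{W} reduced the estimates to a bound on a scalar potential, and solved the equation when the Nijenhuis tensor is small in terms of $\sigma$. The reduction was refined in \cite{TWY,To}. Tosatti, Weinkove and Yau \cite{TWY} proved the conjecture under a sign condition on a modified curvature tensor of the Chern connection. Flatness of this connection does not supply further quasi-K\"ahler examples: Di Scala and Vezzoni \cite{DV} showed that a tamed compact quasi-K\"ahler manifold with trivial Chern holonomy is a torus. The equation has also been solved on torus bundles for volume forms with symmetries (see \cite{TW2,FLSV,BFV}). Two of the applications that Donaldson had in mind, the tamed-to-compatible and the hypersymplectic conjectures, are proved in the recent preprints \cite{O1,O2}.

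Our aim is to study the estimates themselves. The first result makes no assumption on $J$ and describes the only way in which they can fail.

\begin{theorem}\label{main}
Let $(M,J)$ be a compact almost complex four-manifold tamed by $\Omega$, and let $\{\omega_j\}$ be a Calabi--Yau sequence with blow-up set $Z$.
\begin{enumerate}
\item[1.] The sequence is unbounded in $C^\infty$ if and only if there is a non-zero positive $dd^c$-closed $(1,1)$-current $T$ such that $\liminf_j\la T,\omega_j\ra=0$. Such a current is never closed, and it can be chosen with support in $Z$.
\item[2.] If $Z$ has zero Newtonian capacity, then $Z$ is empty and the sequence is bounded in $C^\infty$. This applies whenever $Z$ is a countable union of sets of finite two-dimensional Hausdorff measure.
\end{enumerate}
\end{theorem}

Thus solutions cannot blow up only at points or along pseudoholomorphic curves, which is how Calabi--Yau metrics degenerate when their cohomology class is allowed to move. The criterion in the first part is linear in $\omega_j$, and this allows us to verify it without reference to $\sigma$.

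A Lefschetz fibration $\pi\colon M\to\Sigma$ over a compact Riemann surface will always have connected fibres, each containing at most one critical point. We call it \emph{pseudoholomorphic} if $\pi$ is $J$-holomorphic and $J$ is integrable near the singular fibres, if there are any. Elsewhere the Nijenhuis tensor can be arbitrarily large.

\begin{theorem}\label{fibr}
Let $\pi\colon(M,J)\to\Sigma$ be a pseudoholomorphic Lefschetz fibration, let $\Omega$ tame $J$ and let $\eta$ be an area form on $\Sigma$. There is $k_0$ such that Donaldson's conjecture holds for $(M,J,\Omega+k\,\pi^*\eta)$ for every $k\geq k_0$.
\end{theorem}

The number $k_0$ does not depend on the volume forms, so the solutions need not be close to any adiabatic model. Together with Donaldson's theorem on Lefschetz pencils, this gives the following

\begin{cor}\label{all}
Every compact symplectic four-manifold has a blow-up $M$ carrying an almost K\"ahler structure $(J,\Omega)$ for which Donaldson's conjecture holds. If $b^+=1$, then \eqref{CY} has a unique solution on $(M,J,\Omega)$ for every smooth volume form $\sigma$ with $\int_M\sigma=\int_M\Omega^2$.
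\end{cor}

We do not prove the conjecture for every $J$, since we do not know whether the currents of Theorem \ref{main} can occur.

In section \ref{prel} we show that the $dd^c$-lemma holds for compatible forms up to the differential of a uniformly bounded $1$-form. In section \ref{currents} we construct the current $T$ from a Green function, show that it has finite energy and prove Theorem \ref{main}. Section \ref{lef} contains a fibrewise $dd^c$-lemma for Lefschetz fibrations, and the last section contains the proofs of Theorem \ref{fibr} and Corollary \ref{all}.

\bigskip
\noindent{\sc Notations.} The manifold $M$ is compact, connected and oriented by $J$. For a $1$-form $\gamma$ we put $J\gamma=-\gamma\circ J$, and $d^c\phi=Jd\phi$ for a function $\phi$. The $J$-invariant and anti-invariant parts of a $2$-form $\alpha$ are denoted by $\alpha'$ and $\alpha''$. The positive constants $c$ and $C$ may change from line to line.

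\section{Preliminaries and first results}\label{prel}
Fix an almost Hermitian metric $g$ whose fundamental form satisfies $F\leq\Omega'$, and put $dV=F^2/2$. Distances, balls and unlabelled norms refer to $g$. The self-dual part of a $2$-form is
$$
\alpha^+=\frac{\alpha\wedge F}{F^2}\,F+\alpha''\,.
$$
Given a compatible form $\omega\in[\Omega]$, put $dV_\omega=\omega^2/2=e^SdV$ and define $u$ and $v$ by
$$
\omega\wedge F=v\,dV=u\,dV_\omega\,.
$$
Then $v=e^Su\geq2e^{S/2}$ and $\int v\,dV\leq\int\Omega^2$. The metric of $\omega$ and its Laplacian satisfy
\begin{equation}\label{basic}
\begin{gathered}
\la\gamma_1,\gamma_2\ra_\omega\,dV_\omega=\gamma_1\wedge J\gamma_2\wedge\omega\,,\qquad
\Delta_\omega\phi\,dV_\omega=dd^c\phi\wedge\omega\,,\\
v^{-1}|\gamma|^2\leq|\gamma|_\omega^2\leq u\,|\gamma|^2\,.
\end{gathered}
\end{equation}
We use two results of Tosatti, Weinkove and Yau. The first is proved in \cite[section 3]{TWY}; the second is stated in this form in \cite[Theorem 3.3]{TW1}.

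\begin{theorem}\label{twy}
The following facts hold.
\begin{enumerate}
\item[1.] There are $\Lambda>0$, depending only on $(g,J)$, and $C$, depending also on $\|S\|_{C^2}$, such that
\begin{equation}\label{AY}
\Delta_\omega\log v\geq-\Lambda u-C\,.
\end{equation}
\item[2.] A Calabi--Yau sequence which is bounded in $C^0$ is bounded in $C^\infty$.
\end{enumerate}
\end{theorem}

The constant $\Lambda$ comes from a lower bound for the modified Chern curvature of $g$. It will be important that it depends neither on $S$ nor on $[\Omega]$.

\subsection{Positive currents}
We regard a positive $(1,1)$-current as a $2$-form with measure coefficients, $T=\xi\mu$. Here $\mu=T\wedge F$ is the \emph{trace measure} and $\xi$ is a measurable non-negative $(1,1)$-form with $\xi^+=F/2$. We write $\la T,\alpha\ra=\int T\wedge\alpha$. The current is \emph{$dd^c$-closed}, or \emph{pluriharmonic}, if $\la T,dd^c\phi\ra=0$ for every smooth $\phi$. A compatible form $\omega$ is an example, with $\mu=v\,dV$.

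Near a point $x$ we use the coordinate $z=\exp_x^{-1}\in T_xM\cong\C^2$. The constant structures determined by $J_x$ and $F_x$ are denoted by $J_0$ and $F_0$, so that $J-J_0$ and $F-F_0$ are $O(|z|)$. The functions in the next lemma are regularizations of a function of Chirka (see \cite{IR}).

\begin{lemma}\label{test}
For $x\in M$ and $0<\rho\leq1$ let $R=(\dist(x,\cdot)^2+\rho^2)^{1/2}$. There is a smooth function $\phi$ such that
$$
(dd^c\phi)'\geq(c\rho^2R^{-4}-C)F\,,\qquad |d\phi|\leq CR^{-1},
$$
with constants depending only on $(g,J)$. Consequently every positive $dd^c$-closed current satisfies
\begin{equation}\label{morrey}
\mu(B(x,\rho))\leq C\rho^2\mu(M)\,.
\end{equation}
\end{lemma}
\begin{proof}
Near $x$, for a Euclidean unit vector $X$ and any function $\psi$, we have
$$
dd^c\psi(X,JX)=dd_0^c\psi(X,J_0X)+O(|z||D^2\psi|+|D\psi|)\,.
$$
For $\psi=\log R^2$ the first term on the right is at least $4\rho^2R^{-4}$ and the error is $O(R^{-1})$. For $\psi=R$ the first term is at least $R^{-1}$ and the error is $O(1)$. So we may take for $\phi$ a fixed cut-off of $\log R^2+AR$, with $A$ large. The identity $\la T,dd^c\phi\ra=0$ gives \eqref{morrey}.
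\end{proof}

\subsection{A $dd^c$-lemma with bounded error}
Let $\Delta_H$ be the Hodge Laplacian of $g$ and $\G$ its Green operator. An exact $2$-form $\alpha$ satisfies
\begin{equation}\label{exact}
\alpha=2\,dd^*\G\alpha^+\,.
\end{equation}
The following decomposition is essentially the one used in \cite{W}. What we need is the precise form of the kernel of the error term.

\begin{prop}\label{PB}
There are classical pseudodifferential operators of order $-2$, $P$ on functions and $Q$ from functions to $1$-forms, such that
\begin{equation}\label{PQ}
dd^*\G(wF)=dd^cPw+dQw
\end{equation}
for every distribution $w$. Near the diagonal their kernels are
$$
P(x,z)=-\frac{1}{4\pi^2|z|^2}+O(|z|^{-1})\,,\qquad
Q(x,z)=\frac{\re q_x(z)}{|z|^4}+O(|z|^{-1})\,,
$$
where $q_x$ is a \emph{holomorphic} quadratic form with values in $T_x^*M\otimes\C$.
\end{prop}
\begin{proof}
The operator $Lf=2\,dd^cf\wedge F/F^2$ has the principal part of the Laplacian and no term of order zero. It has index zero and, by the maximum principle, its kernel consists of the constants and its image contains no non-zero constant. So for every $w$ there are a unique constant $\lambda(w)$ and a unique $f=Pw$ of mean zero with $Lf=w-\lambda(w)$. Applying \eqref{exact} to $dd^cf$ we obtain \eqref{PQ}, with
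$$
Qw=d^*\G\big(\lambda(w)F-2(dd^cf)''\big)\,.
$$
If $\{\theta^1,\theta^2\}$ is a $(1,0)$-coframe and $\partial f=\sum f_k\theta^k$, then $dd^cf=-2i\,d\partial f$ gives
\begin{equation}\label{nij}
(dd^cf)^{0,2}=-2i\sum_kf_k\,(d\theta^k)^{0,2}\,.
\end{equation}
Only derivatives of $f$ of type $(1,0)$ appear here. Likewise, the Euclidean operator $d^*$ on $(0,2)$-forms involves only the derivatives $\partial/\partial z_l$. Hence the principal part of $Q$ at $x$ is a linear combination of the operators $\partial_{z_k}\partial_{z_l}\Delta^{-2}$ and their conjugates. The fundamental solution of $\Delta^2$ on $\C^2$ is a multiple of $\log|z|^2$, and $\partial_{z_k}\partial_{z_l}\log|z|^2=-\ov z_k\ov z_l|z|^{-4}$. Finally, operators of order $-3$ have kernels $O(|z|^{-1})$.
\end{proof}

The bound \eqref{morrey} just fails to make $|z|^{-2}$ integrable. For the kernel of $Q$, however, there is a cancellation. Fix a smooth function $0\leq\chi\leq1$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For small $r$, let $Q_r$ be the operator with kernel $\chi(|z|/r)Q(x,z)$.

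\begin{lemma}\label{cancel}
Let $T$ be a positive $(1,1)$-current such that $dT$ is a measure. At every point $x$ where $\int\dist(x,\cdot)^{-2}d\mu<\infty$, we have
\begin{equation}\label{Qr}
|Q_r\mu(x)|\leq C\Big(\frac{\mu(B(x,r))}{r^2}+\int_{B(x,r)}\frac{d\mu+d|dT|}{|z|}\Big)\,.
\end{equation}
\end{lemma}
\begin{proof}
Denote the expression in brackets by $N$, and let
$$
\chi_\varepsilon=\chi(|z|/r)\big(1-\chi(|z|/\varepsilon)\big)\,.
$$
The hypothesis on $x$ implies $\varepsilon^{-2}\mu(B(x,\varepsilon))\to0$. Therefore, if $\gamma$ is a $1$-form which is smooth for $z\neq0$ and satisfies $|\gamma|\leq C|z|^{-1}$, integration by parts gives
\begin{equation}\label{stokes}
|\la T,\chi_\varepsilon\,d\gamma\ra|\leq CN+o(1)\qquad(\varepsilon\to0)\,.
\end{equation}
In the rest of the proof types refer to $J_0$. Let $\ell=\log|z|^2$. The form $i\partial\dbar\ell$ is non-negative and $O(|z|^{-2})$, so $T\wedge i\partial\dbar\ell\geq-C|z|^{-1}\mu$. By \eqref{stokes} with $\gamma=i\dbar\ell$,
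\begin{equation}\label{FS}
\int\chi_\varepsilon\,|T\wedge i\partial\dbar\ell|\leq CN+o(1)\,.
\end{equation}
Let $q$ be a component of $q_x$. The bounded function $\psi=q|z|^{-2}$ satisfies $\dbar\psi=-\psi\dbar\ell$. Since $i\partial\dbar\ell+i\partial\ell\wedge\dbar\ell=2|z|^{-2}F_0$, we obtain
$$
\frac{q}{|z|^4}\,F_0=\psi\,i\partial\dbar\ell+\frac12\big(d(i\psi\,\partial\ell)\big)^{1,1}\,.
$$
Pair this identity with $\chi_\varepsilon T$. Replacing $F_0$ by $F$, and the last $(1,1)$-part by the whole form, produces errors bounded by $C\int_{B(x,r)}|z|^{-1}d\mu$. The two terms on the right are then bounded by \eqref{FS} and \eqref{stokes}. Letting $\varepsilon\to0$ proves \eqref{Qr}.
\end{proof}

\begin{cor}\label{ddc}
Every compatible form $\omega\in[\Omega]$ can be written as
\begin{equation}\label{dec}
\omega=\Omega+dd^cf+db\,,\qquad |b|\leq\beta\,,\quad f\leq C\,,\quad\int e^{-\kappa_0f}dV\leq C\,,
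\end{equation}
where $f,b$ are smooth and $\beta,\kappa_0,C>0$ depend only on $(g,J,\Omega)$.

If moreover $\int_{B(x,r)}v\,dV\leq C_1r^{2+\delta}$ for all $x$ and $r$, with $C_1,\delta>0$ fixed, then $f$ is uniformly bounded and $b$ lies in a fixed compact subset of $C^0$.
\end{cor}
\begin{proof}
Since $2\omega^+=vF$, by \eqref{exact} and \eqref{PQ} we can take $f=Pv$ and $b=Qv-2d^*\G\Omega^+$. The bound on $b$ follows from Lemma \ref{cancel} and \eqref{morrey}. The kernel of $P$ is bounded above, so $f\leq C$. Moreover $|f(x)|\leq C\int\dist(x,\cdot)^{-2}v\,dV$, and such a potential of a function satisfying \eqref{morrey} is exponentially integrable (see \cite[Lemma 7.20]{GT}).

Under the additional hypothesis this potential is bounded, and Lemma \ref{cancel} gives $|Q_rv|\leq C(r^\delta+r)$. Since $(Q-Q_r)v$ is bounded in $C^1$ for each $r$, the forms $b$ lie in a totally bounded subset of $C^0$.
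\end{proof}

\section{Pluriharmonic currents\\ and proof of Theorem \ref{main}}\label{currents}
In this section the constants $C$ may also depend on $\|S\|_{C^2}$. We first show that the second part of Corollary \ref{ddc} applies to every Calabi--Yau sequence.

\begin{prop}\label{holder}
There is $\delta>0$ such that every compatible $\omega\in[\Omega]$ satisfies $\int_{B(x,\rho)}v\,dV\leq C\rho^{2+\delta}$.
\end{prop}
\begin{proof}
With the notation of \eqref{dec}, put
$$
\kappa=\min\Big(\kappa_0,\frac1{2\beta^2}\Big)\,,\qquad\varepsilon=\frac{\kappa}{4\Lambda}\,,\qquad h=v^\varepsilon e^{-\kappa f}\,.
$$
All integrals are taken with respect to $dV_\omega$. Let $E=\int h^{-1}|dh|^2_\omega$ and $U=\int hu$. Wedging \eqref{dec} with $h\omega$, integrating by parts and using \eqref{basic} and $\Omega'\geq F$, we get
$$
-\int\la dh,df\ra_\omega\leq2\int h-U+\beta\sqrt{EU}\,.
$$
By \eqref{AY} we also have $\int\la dh,d\log v\ra_\omega\leq\Lambda U+C\int h$. Since $d\log h=\varepsilon\,d\log v-\kappa\,df$, it follows that
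$$
E\leq(\varepsilon\Lambda-\kappa)U+\kappa\beta\sqrt{EU}+C\int h\leq\frac12E-\frac\kappa2U+C\int h\,.
$$
The part of $C\int h$ coming from the set $\{u\geq4C/\kappa\}$ is at most $\kappa U/4$. On the complement $h$ is bounded by a multiple of $e^{-\kappa f}$. Hence $E+U\leq C$.

Now let $\phi$ and $R$ be as in Lemma \ref{test}, and put $I(\rho)=\int huR^{-2}$. Then
$$
c\int hu\,\rho^2R^{-4}\leq CU+\int h\Delta_\omega\phi=CU-\int\la dh,d\phi\ra_\omega\leq C+C\sqrt{EI}\,.
$$
This says that $-\rho\,I'(\rho)\leq C\sqrt{1+I(\rho)}$. As $I(1)\leq U$, we obtain $I(\rho)\leq C(1+\log^2\rho)$. Since $f\leq C$, this gives
$$
\int_{B(x,\rho)}v^{1+\varepsilon}\leq C\rho^2(1+\log^2\rho)\,.
$$
By H\"older's inequality, the claim holds for any $\delta<2\varepsilon/(1+\varepsilon)$.
\end{proof}

\subsection{The current associated to an unbounded sequence}
\begin{definition}
A positive $(1,1)$-current $T$ is called \emph{admissible} if it is $dd^c$-closed, $\la T,F\ra=1$ and
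\begin{equation}\label{torsion}
\la T,d\gamma\ra^2\leq3\Lambda\,\la T,\gamma\wedge J\gamma\ra
\end{equation}
for every smooth real $1$-form $\gamma$.
\end{definition}

The admissible currents form a weakly compact set which depends only on $(g,J)$. Since $\gamma\wedge J\gamma\leq|\gamma|^2F$, condition \eqref{torsion} implies that $dT$ is a measure, with $|dT|=\tau\mu$ and $\int\tau^2d\mu\leq3\Lambda$.

The next proof uses the level sets of a Green function of the unknown metric, as is done in the K\"ahler case in \cite{GPS}.

\begin{prop}\label{green}
Let $\{\omega_j\}$ be a Calabi--Yau sequence which is unbounded in $C^0$. Then there is an admissible current $T$, supported in the blow-up set, such that $\la T,\omega_j\ra\to0$ along a subsequence.
\end{prop}
\begin{proof}
We may assume that $K_j=\max v_j\to\infty$. We omit the index $j$ when possible, and integrate functions with respect to $dV_\omega$. Let $x$ be a maximum point of $v$ and let $G>0$ be the Green function of $1-\Delta_\omega$ with pole at $x$. Then $\int G=1$ and
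\begin{equation}\label{G}
\zeta(x)=\int\la dG,d\zeta\ra_\omega+\int G\zeta
\end{equation}
for every Lipschitz function $\zeta$. Put $m=\int Gu$. By \eqref{AY} and Jensen's inequality,
$$
\log K=\int G\,(\log v-\Delta_\omega\log v)\leq\log(Cm)+\Lambda m+C\,.
$$
Therefore
\begin{equation}\label{logK}
m\to\infty\,,\qquad\log K\leq(\Lambda+o(1))\,m\,.
\end{equation}

We claim that $G$ can be truncated at the level $K^3$ with little change in $m$. For $t\geq1$ let $\zeta=\min\{(G-t)_+/t,1\}$. By \eqref{G} we have $\int|d\zeta|_\omega^2\leq1/t$. Since $\int_{\{G>t\}}u\leq m/t$, \eqref{basic} gives
$$
\int|d\zeta|\leq\Big(\int|d\zeta|^2_\omega\Big)^{1/2}\Big(\int_{\{G>t\}}v\Big)^{1/2}\leq\frac{C\sqrt m}{t}\,.
$$
Also $\int\zeta\leq1/t$. The Sobolev embedding $W^{1,1}\subset L^{4/3}$ for the fixed metric $g$ now shows that $\{G>2t\}$ has volume at most $Cm^{2/3}t^{-4/3}$. As $u\leq CK$,
$$
\int(G-K^3)_+\,u\leq CKm^{2/3}\int_{K^3}^\infty t^{-4/3}dt\leq Cm^{2/3}\,.
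$$
So the function $H=1+\min\{G,K^3\}$ satisfies $\widetilde m:=\int Hu=(1+o(1))\,m$, as claimed.

Taking $\zeta=\log H$ in \eqref{G} and using \eqref{logK}, we get
\begin{equation}\label{H1}
\int H^{-1}|dH|_\omega^2\leq\log(1+K^3)\leq(3\Lambda+o(1))\,\widetilde m\,.
\end{equation}
Moreover $H-1$ is a minimum of two supersolutions. Thus $(1-\Delta_\omega)(H-1)$ is a positive measure, of mass $\int(H-1)\leq1$, and
\begin{equation}\label{H2}
\Big|\int H\Delta_\omega\phi\Big|\leq2\sup|\phi|
\end{equation}
for every smooth $\phi$.

The positive currents $T_j=H_j\omega_j/\widetilde m_j$ satisfy $\la T_j,F\ra=1$, and a subsequence converges weakly to a current $T$. By \eqref{H2}, $T$ is $dd^c$-closed. Integrating by parts and using the Cauchy--Schwarz inequality and \eqref{H1}, we see that $T_j$ satisfies \eqref{torsion} with the constant $3\Lambda+o(1)$. Hence $T$ is admissible. Since $\int H\leq C$ and $\widetilde m\to\infty$, the current $T$ vanishes on every open set where the $v_j$ are uniformly bounded. For the same reason
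$$
\la T_j,\omega_j\ra=\frac{2}{\widetilde m_j}\int H_j\longrightarrow0\,.
$$

It remains to replace $T_j$ by $T$ in this limit. Write $\omega_j=\Omega+dd^cf_j+db_j$ as in \eqref{dec}. By Proposition \ref{holder} and Corollary \ref{ddc}, the $f_j$ are uniformly bounded and we may assume that the $b_j$ converge uniformly. By \eqref{H2}, $\la T_j,dd^cf_j\ra\to0$, while $\la T,dd^cf_j\ra=0$. The measures $dT_j$ have bounded mass and converge weakly to $dT$, so $\la T_j-T,db_j\ra\to0$. Hence $\la T_j-T,\omega_j\ra\to0$.
\end{proof}

\subsection{The energy of an admissible current}
On a compact K\"ahler manifold, positive $dd^c$-closed $(1,1)$-currents have finite energy by a theorem of Forn{\ae}ss and Sibony \cite{FS}. We follow their idea of comparing the energy with a regularized self-intersection; to our knowledge, regularized intersections of currents are also used in \cite{O1}. The additional term due to the Nijenhuis tensor is controlled by Lemma \ref{cancel}.

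\begin{prop}\label{energy}
If $T$ is admissible, then $dT$ belongs to the Sobolev space $W^{-1,2}$.
\end{prop}
\begin{proof}
Let $\alpha$ be a smooth $2$-form with harmonic part $\alpha_0$. The Hodge decomposition gives $\int\alpha^2=\int\alpha_0^2+2\int\alpha\wedge dd^*\G\alpha$. Substituting $\alpha=2\alpha^+-*\alpha$ in the last factor, we find
$$
2\,(d\alpha,\G d\alpha)_{L^2}=\int\alpha_0^2-\int\alpha^2+2\int\alpha\wedge dd^*\G(2\alpha^+)\,.
$$
Let $\mathcal S_t=e^{-t\Delta_H}$, with $0<t\leq1$, and take $\alpha=\mathcal S_{t/2}T$. Then $\alpha_0$ does not depend on $t$. Since $2T^+=\mu F$, equation \eqref{PQ} gives, with $f=P\mu$,
\begin{equation}\label{en}
2\,(d\alpha,\G d\alpha)_{L^2}=\int\alpha_0^2-\la T,\mathcal S_tT\ra+2\la T,d\mathcal S_td^cf\ra+2\la T,d\mathcal S_tQ\mu\ra\,.
\end{equation}
It suffices to bound the right-hand side from above independently of $t$.

Write $s=\dist(x,y)$ and $p_t=1+t^{-2}e^{-s^2/8t}$. By the standard expansion of the heat kernel, the kernel of $\mathcal S_t$ is
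$$
k_t(x,y)\,\Pi_{xy}+O(t\,p_t)\,,
$$
where $\Pi_{xy}$ is the Levi-Civita parallel transport and $k_t\geq0$ is the Gaussian $(4\pi t)^{-2}e^{-s^2/4t}$, cut off inside the injectivity radius. By \eqref{morrey}, $\int t\,p_t(x,y)\,d\mu(y)\leq C$.

Since $\xi\geq0$, we have $|\xi^-|\leq|\xi^+|=|F|/2$. Hence
$$
*(\xi_x\wedge\Pi_{xy}\xi_y)\geq\frac14\big(\la F_x,\Pi_{xy}F_y\ra-|F|^2\big)=-\frac18|F_x-\Pi_{xy}F_y|^2\geq-Cs^2\,.
$$
As $s^2k_t\leq Ct\,p_t$, this gives $\la T,\mathcal S_tT\ra\geq-C$.

Next, $J\mathcal S_tdf=d^c\mathcal S_tf$ and $T$ is $dd^c$-closed, so
$$
\la T,d\mathcal S_td^cf\ra=\la T,d([\mathcal S_t,J]df)\ra\,.
$$
The kernel of the commutator is $O(\sqrt t\,p_t)$ and the kernel of $dP$ is $O(s^{-3})$. Therefore, by \eqref{morrey},
$$
|[\mathcal S_t,J]df|(x)\leq C\sqrt t\int(s+\sqrt t)^{-3}d\mu(y)\leq C\,.
$$
Since $dT$ has finite mass, the third term of \eqref{en} is bounded.

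Finally, Lemma \ref{cancel} gives $|Q\mu|(x)\leq C+C\int s^{-1}\tau(y)\,d\mu(y)$ for almost every $x$. The convolution of $s^{-1}$ with $p_t$ is at most $Cs^{-1}$, so $\mathcal S_tQ\mu$ satisfies a bound of the same form at every point. Thus
$$
|\la T,d\mathcal S_tQ\mu\ra|\leq C+C\iint\frac{\tau(x)\tau(y)}{s}\,d\mu(x)\,d\mu(y)\leq C+C\int\tau^2d\mu\leq C\,,
$$
where we used $2\tau(x)\tau(y)\leq\tau(x)^2+\tau(y)^2$ and $\int s^{-1}d\mu(y)\leq C$.
\end{proof}

We are ready to prove the first theorem.

\begin{proof}[Proof of Theorem $\ref{main}$]
If the sequence is bounded, then $\omega_j\geq cF$, and so $\la T,\omega_j\ra\geq c\la T,F\ra$ for every positive current $T$. If it is unbounded in $C^\infty$, it is unbounded in $C^0$ by Theorem \ref{twy}, and Proposition \ref{green} provides an admissible current $T$ supported in $Z$ with $\liminf\la T,\omega_j\ra=0$. A non-zero closed positive current would satisfy $\la T,\omega_j\ra=\la T,\Omega\ra>0$. This proves the first part.

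Suppose that the sequence is unbounded and $Z$ has zero capacity. Then the smooth forms vanishing near $Z$ are dense in $W^{1,2}$. By Proposition \ref{energy}, $dT$ is a continuous functional on $W^{1,2}$, and it is supported in $Z$. Hence $dT=0$, a contradiction. In dimension four, a countable union of sets of finite two-dimensional Hausdorff measure has zero capacity (see \cite[section 4.7]{EG}).
\end{proof}

\begin{rem}
Since it carries a positive $dd^c$-closed current, a non-empty blow-up set has no neighbourhood with a smooth strictly plurisubharmonic function. In particular it cannot be contained in a small ball.
\end{rem}

\section{Pseudoholomorphic Lefschetz fibrations}\label{lef}
In view of Proposition \ref{green}, Donaldson's conjecture holds for $(M,J,\Omega)$ as soon as $\la T,\omega\ra$ has a positive lower bound, as $T$ ranges over the admissible currents and $\omega$ over the compatible forms in $[\Omega]$. In this section we collect what is needed to check this on a fibration. We denote by $j$ the complex structure of $\Sigma$ and by $X_z$ the fibre over $z\in\Sigma$. The form $\pi^*\eta$ is closed, $J$-invariant and non-negative.

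\subsection{Examples}
Let $M$ be an oriented surface bundle over $\Sigma$. Any smooth family of complex structures on the fibres, together with any horizontal distribution, defines a $J$ for which the bundle is pseudoholomorphic. Singular fibres are handled by a variant of the construction of Thurston and Gompf (see \cite[section 10.2]{GS}).

\begin{prop}\label{examples}
Every compact symplectic four-manifold has a blow-up $M$ with an almost K\"ahler structure $(J,\Omega)$ and a pseudoholomorphic Lefschetz fibration over $\C\mathbb P^1$.
\end{prop}
\begin{proof}
Perturb the symplectic form to a rational one and blow up the base points of a Lefschetz pencil given by \cite{D1}. We obtain a Lefschetz fibration $\pi\colon M\to\C\mathbb P^1$ and a closed form $\alpha$ with positive integral on each component of each fibre.

By plumbing, $\pi$ can be identified with a holomorphic family of curves over a small disc around each critical value. A line bundle of positive degree on each component of the central fibre is relatively ample. So, after shrinking the disc, $[\alpha]$ contains a K\"ahler form on its preimage. Cover the rest of the base by discs of regular values, and over each of them choose a closed form in $[\alpha]$ which is positive on the fibres. Write all these forms as $\alpha+d\gamma_i$, and let $\{\rho_i\}$ be a subordinate partition of unity on the base. The form
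$$
\Omega_0=\alpha+d\sum_i(\rho_i\circ\pi)\gamma_i
$$
is closed, positive on the fibres and K\"ahler near the singular ones.

Extend the complex structure of the fibres from a neighbourhood of the singular fibres to all of $M$, and define $J$ on the $\Omega_0$-orthogonal complement of the fibres by lifting $j$. Near the singular fibres this is the given integrable structure. The form $\Omega_0$ is $J$-invariant, and $\Omega=\Omega_0+k\pi^*\eta$ is compatible with $J$ for large $k$.
\end{proof}

\subsection{A fibrewise $dd^c$-lemma}
The constant $\beta$ of Corollary \ref{ddc} grows with the cohomology class. On a fibration the error term can be bounded using only the area of the fibres.

\begin{prop}\label{fibrewise}
Let $\pi$ be a pseudoholomorphic Lefschetz fibration. There is a constant $C$ with the following property. If $a$ is a real $1$-form such that $(da)''=0$ and $\int_{X_z}|da|_{X_z}|\leq1$ for every regular value $z$, then
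$$
da=dd^cf+db_1+db_2\,,
$$
where $f,b_1,b_2$ are smooth, $\|b_1\|_{C^{1/2}}\leq C$ and $b_2\wedge Jb_2\leq C\pi^*\eta$.
\end{prop}
\begin{proof}
Choose disjoint coordinate discs $D=\{|z|<5\}$ around the critical values, over which $J$ is integrable. Let $\Sigma_r$ be the complement of the discs $\{|z|<r\}$, and let $\Sigma^*$ be the set of regular values. A subscript $X$ denotes an operator along the fibres. Taking $\theta^1=\pi^*dz$ in \eqref{nij}, we see that over $\Sigma^*$ the form $(dd^c\phi)^{0,2}$ is a complex linear function of $\partial_X\phi$ alone. It vanishes over the discs.

Let $\mathcal H\to\Sigma^*$ be the flat bundle with fibres $H^1(X_z,\R)$, and let $\nabla$ be its connection. The pairing $h_1\cdot h_2=\int_{X_z}h_1\wedge h_2$ is parallel. Identifying classes with harmonic forms, we get a complex structure $J$ on $\mathcal H$ and a metric $|h|^2=h\cdot Jh$. The operator
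$$
(\D h)(Y)=\nabla_{jY}h-J\nabla_Yh
$$
is a real linear Cauchy--Riemann operator. Let $h(z)$ be the harmonic part of $a|_{X_z}$.

\smallskip
\emph{Step 1: $|\D h|\leq C$, and $\D h=0$ on the punctured discs.}
By Hodge theory on the fibres, over $\Sigma^*$ we can write $a=a_1+d\psi+d^c\phi$, where $a_1$ restricts to $h(z)$ on $X_z$. If $\widetilde Y$ is a lift of $Y$, then the restriction of $\iota_{\widetilde Y}da_1$ to $X_z$ is closed and represents $\nabla_Yh$. Moreover $J\widetilde Y$ is a lift of $jY$. Hence $(\D h)(Y)$ is the harmonic part of the restriction of
$$
\iota_{J\widetilde Y}da_1-J\iota_{\widetilde Y}da_1\,.
$$
This expression depends only on $(da_1)''=-(dd^c\phi)''$. So $\D h$ vanishes on the punctured discs, and elsewhere $|\D h|\leq C\|d_X\phi\|_{L^1(X_z)}$. This norm is bounded because $dd^c\phi=da$ on $X_z$.

\smallskip
\emph{Step 2: the form $a$ over a disc $D$.}
Let $V=\pi^{-1}(D)$. The fibres are reduced and connected, so $\dim H^1(X_z,\mathcal O)$ is constant. By Grauert's theorem $R^1\pi_*\mathcal O$ is free on $D$, with fibres $H^1(X_z,\mathcal O)$, and its space of sections is $H^1(V,\mathcal O)$. Fix $\dbar$-closed $(0,1)$-forms $\gamma_l$ on $V$ representing a frame. Since $\dbar a^{0,1}=0$, there are holomorphic functions $c_l$ on $D$ such that $a^{0,1}-\sum c_l\gamma_l$ is $\dbar$-exact. Thus
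\begin{equation}\label{disc}
a=a_D+d\psi_D+d^c\phi_D\quad\text{on }V,\qquad a_D=2\re\sum_lc_l\gamma_l\,.
\end{equation}
For $z\neq0$, the form $h(z)$ is the harmonic part of $a_D|_{X_z}$. It follows that $h(z)$ and $(c_l(z))$ determine each other by a linear isomorphism depending smoothly on $z$. It also follows that $|h(z)|\leq\|a_D\|_{L^2(X_z)}$ stays bounded as $z\to0$, by a constant which for now depends on $a$.

\smallskip
\emph{Step 3: the bound on $h$.}
The differential of the $1$-form $h\cdot\nabla h$ takes on $(Y,jY)$ the value
$$
2\,\nabla_Yh\cdot\nabla_{jY}h=2|\nabla_Yh|^2+2\,\nabla_Yh\cdot(\D h)(Y)\,.
$$
By Stokes' theorem and the Cauchy--Schwarz inequality,
$$
\int\zeta^2|\nabla h|^2\leq C\int\zeta^2|\D h|^2+C\int|d\zeta|^2|h|^2
$$
for every $\zeta\in C_c^\infty(\Sigma^*)$. Since $h$ is bounded, the last term tends to zero along logarithmic cut-offs. So Step 1 gives $\|\nabla h\|_{L^2(\Sigma^*)}\leq C$. By the Poincar\'e inequality there is a parallel section $h_0$ of $\mathcal H$ such that $\|h-h_0\|_{L^2(\Sigma_1)}\leq C$.

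The section $h_0$ is induced by a closed $1$-form on $M$. Indeed, it annihilates the vanishing cycles by the Picard--Lefschetz formula, and so it defines an element of $H^0(\Sigma,R^1\pi_*\R)$. The differential from this space to $H^2(\Sigma,\R)$ in the Leray spectral sequence is zero, because $\int\pi^*\eta\wedge\Omega>0$. Subtracting this closed form from $a$, we may assume that $h_0=0$.

Interior $L^p$ estimates for $\D$ now give $\|h\|_{C^{1/2}(\Sigma_2)}\leq C$. By the maximum principle and the Cauchy estimates, the functions $c_l$ are bounded in $C^1$ on $\{|z|\leq4\}$.

\smallskip
\emph{Step 4: the form $b_1$.}
Let $\widehat h$ be the $1$-form over $\Sigma^*$ which equals $h(z)$ on $X_z$ and vanishes on the $g$-orthogonal complement of the fibres. Using a cut-off on the base, let $b_1$ interpolate between $a_D$ over $\{|z|\leq3\}$ and $\widehat h$ over $\Sigma_4$. Then $\|b_1\|_{C^{1/2}}\leq C$, and the harmonic part of $b_1|_{X_z}$ is $h(z)$.

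Over $\Sigma_2$ we have $b_1=\Phi(h)$, where $\Phi\colon\pi^*\mathcal H\to T^*M$ is a fixed smooth bundle map commuting with $J$. In a local coordinate $z=x+iy$ on the base, $dy=Jdx$ and
$$
db_1=dx\wedge\Phi(\nabla_xh)+Jdx\wedge J\Phi(\nabla_xh)+O(|\D h|+|h|)\,.
$$
The sum of the first two terms is $J$-invariant and vanishes on the fibres. Hence $(db_1)''$ and $db_1|_{X_z}$ are bounded over $\Sigma_2$.

\smallskip
\emph{Step 5: the form $b_2$.}
On each regular fibre $a-b_1$ has no harmonic part, so it has the form $d\psi+d^cf$, with $\psi$ and $f$ unique up to constants. Patching these functions with those of \eqref{disc} by a cut-off on the base, we obtain smooth functions on $M$ such that
$$
a=b_1+d\psi+d^cf+b_2\,,
$$
where $b_2$ vanishes on the fibres and is zero over $\{|z|\leq2\}$. For $z\in\Sigma_2$ the function $w=\Delta_Xf$ is bounded in $L^1(X_z)$, by Step 4.

Locally on the base write $b_2=2\re(\vartheta\,d\ov z)$, so that $(db_2)^{0,2}=\dbar\vartheta\wedge d\ov z$. The equation $(da)^{0,2}=0$ becomes
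$$
\dbar_X\vartheta=\nu\,\partial_Xf+e\,,
$$
where $\nu\colon\Lambda^{1,0}X_z\to\Lambda^{0,1}X_z$ is a fixed smooth complex linear map and $|e|\leq C$ by Step 4. Let $\dbar_X^{-1}=(\dbar_X^*\dbar_X)^{-1}\dbar_X^*$, with values in the functions of mean zero. Up to its mean on $X_z$, the function $\vartheta$ equals
$$
\dbar_X^{-1}\nu\,\partial_X\Delta_X^{-1}w+\dbar_X^{-1}e\,.
$$
The second term is bounded. In the first term, $w$ is acted on by a classical pseudodifferential operator of order $-2$ on a surface. In a holomorphic coordinate $t$ on $X_z$, its principal part is a smooth multiple of $\partial_{\ov t}^{-2}$, which has the bounded kernel $\ov t/(\pi t)$. Operators of order $-3$ on a surface also have bounded kernels. Hence the first term is at most $C\|w\|_{L^1(X_z)}\leq C$, uniformly for $z\in\Sigma_2$.

The fibrewise means of $\vartheta$ define a smooth $1$-form $\gamma$ on $\Sigma$, vanishing near the critical values. We have $d\gamma=dd^cf_0$ for some function $f_0$ on $\Sigma$. Replacing $b_2$ by $b_2-\pi^*\gamma$ and $f$ by $f+\pi^*f_0$, we obtain $b_2\wedge Jb_2\leq C\pi^*\eta$.
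\end{proof}

\subsection{Vertical currents}
\begin{lemma}\label{vertical}
Let $T$ be a positive $dd^c$-closed current such that $\la T,\pi^*\eta\ra=0$. Then $T$ is closed.
\end{lemma}
\begin{proof}
By \eqref{morrey}, $\mu$ gives no mass to the critical points. At $\mu$-almost every other point, positivity and the hypothesis force $T$ to be tangent to the fibre. Disintegrating $\mu$ over $\Sigma$, we write $T=\int T_z\,d(\pi_*\mu)(z)$, where $T_z$ is a positive current carried by the smooth part of $X_z$ and tangent to it.

For $\psi\in C^\infty(\Sigma)$ and $\phi\in C^\infty(M)$, the forms $dd^c(\phi\,\pi^*\psi)$ and $\pi^*\psi\,dd^c\phi$ agree on the fibres. Hence almost every $T_z$ is $dd^c$-closed. By Weyl's lemma, $T_z$ is given by a non-negative harmonic function on the smooth part of $X_z$. Such a function is constant on each component, because the components are compact Riemann surfaces with finitely many punctures. So almost every $T_z$ is a combination of closed curves, and $T$ is closed.
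\end{proof}

\section{Proof of Theorem \ref{fibr}}
\begin{proof}[Proof of Theorem $\ref{fibr}$]
Let $\Omega_k=\Omega+k\pi^*\eta$, with $k\geq0$, and let $g$ be the metric with fundamental form $F=\Omega'$. Since $\Omega_k'\geq F$, we can use this metric, and hence the same set of admissible currents, for every $k$.

Suppose that the conjecture fails for a sequence $k_n\to\infty$. By Theorem \ref{twy} and Proposition \ref{green}, there are admissible currents $T_n$ and compatible forms $\omega_n=\Omega_{k_n}+da_n$ such that
$$
\la T_n,\omega_n\ra\leq\frac1n\,.
$$
The form $d(a_n-a_1)$ is $J$-invariant. It restricts to $\omega_n-\omega_1$ on each fibre, where its $L^1$ norm is therefore at most $2\int_{X_z}\Omega$. We apply Proposition \ref{fibrewise} to it and absorb the fixed form $a_1$ in $b_1$. This gives
$$
\omega_n=\Omega+k_n\pi^*\eta+dd^cf_n+db_{1,n}+db_{2,n}\,,
$$
where $\|b_{1,n}\|_{C^{1/2}}\leq C$ and $b_{2,n}\wedge Jb_{2,n}\leq C\pi^*\eta$, with $C$ independent of $n$.

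Put $y_n=\la T_n,\pi^*\eta\ra$, a bounded non-negative sequence. Pairing the last equation with $T_n$ and applying \eqref{torsion} to $b_{2,n}$, we obtain
\begin{equation}\label{last}
1+k_ny_n\leq\frac1n+|\la T_n,db_{1,n}\ra|+C\sqrt{y_n}\,.
\end{equation}
The right-hand side is bounded, again by \eqref{torsion}, and so $y_n\to0$.

Along a subsequence, $T_n$ converges weakly to an admissible current $T$ and $b_{1,n}$ converges uniformly. Since $\la T,\pi^*\eta\ra=0$, the current $T$ is closed by Lemma \ref{vertical}. Thus the measures $dT_n$ have bounded mass and converge weakly to zero, and so $\la T_n,db_{1,n}\ra\to0$. Hence the right-hand side of \eqref{last} tends to zero, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{all}$]
Take $(M,J,\Omega)$ as in Proposition \ref{examples}. For large $k$ the form $\Omega+k\pi^*\eta$ is compatible with $J$, and the conjecture holds for it by Theorem \ref{fibr}. We rename this form $\Omega$.

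Blowing up does not change $b^+$. If $b^+=1$, write $\sigma=e^\phi\Omega^2$ and consider the equations
$$
\omega_t^2=e^{t\phi+c_t}\Omega^2\,,\qquad[\omega_t]=[\Omega]\,,\qquad0\leq t\leq1\,,
$$
where the constants $c_t$ normalize the volume. The set of $t$ for which there is a compatible solution contains $0$. It is open by \cite[Proposition 1]{D2}, and it is closed by the estimates. Uniqueness is proved in \cite{D2} (see also \cite[section 2]{TW1}).
\end{proof}

\end{document}
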